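\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=3cm,right=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Constructing links of isolated singularities and non-compact real algebraic manifolds in high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed submanifold $K\subset S^{n-1}$ of codimension at least three that bounds a submanifold of the ball is the link of an isolated singularity of a real algebraic set in $\R^n$. In codimension two the same holds if $K$ bounds a submanifold of the sphere. No assumption is made on normal bundles. The construction also gives the non-compact version of Nash's embedding conjecture in codimension at least three: a properly embedded submanifold of $\R^n$ can be moved onto a non-singular real algebraic set if and only if it is tame at infinity. We also find an obstruction, which shows that a closed connected surface in $S^4$ is the link of an isolated singularity if and only if its normal Euler number is zero.
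\end{abstract}

\section{Introduction}\label{sec:intro}

Near an isolated singular point a real algebraic set is a cone over a closed submanifold of a small sphere, the link of the singularity \cite{milnor}. For complex plane curves only very special links occur. The real case is far more flexible. Akbulut and King proved that every classical link occurs for a surface in $\R^4$ \cite{ak:knots}. Bode used parametrisations of braids to write down explicit polynomials, first for certain families \cite{bode:constructing} and later for all links \cite{bode:semi}.

In this paper we ask which knots occur in arbitrary dimension and codimension. A point of an algebraic set $V\subset\R^n$ is \textit{non-singular of codimension $k$} if, near that point, $V$ is the zero set of $k$ polynomials that vanish on all of $V$ and have independent gradients. We call a closed smooth submanifold $K\subset S^{n-1}$ of codimension $k$ \textit{weakly algebraic} if it is the link at the origin of an algebraic set whose other points near the origin are non-singular of codimension $k$.

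The term is taken from \cite{bode:constructing}, where $V$ is the zero set of a map $\R^4\to\R^2$ with a weakly isolated singularity. We do not require $V$ to be given by $k$ equations, since that would force the normal bundle of $K$ to be trivial. The stronger notion of isolation, which leads to fibered links and to the conjecture of Benedetti and Shiota \cite{bs}, is not considered here.

A weakly algebraic link bounds an abstract compact manifold \cite{ak:isolated}. In the other direction, the general theorem of \cite{ak:knots} says that $K$ is weakly algebraic if it bounds a submanifold of the sphere with trivial normal bundle. We remove the condition on the normal bundle and, in codimension at least three, replace the sphere by the ball.

\begin{theorem}\label{thm:links}
Let $K\subset S^{n-1}$ be a non-empty closed smooth submanifold of codimension $k\geq2$. Suppose that
\begin{itemize}
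\item[(a)] $K$ is the boundary of a compact submanifold of $S^{n-1}$, or
\item[(b)] $k\geq3$ and $K$ is the boundary of a compact neat submanifold of the ball $B^n$.
\end{itemize}
Then there exists a real algebraic set $V\subset\R^n$ containing the origin such that
\begin{itemize}
\item all other points of $V$ near the origin are non-singular of codimension $k$,
\item $V\cap S^{n-1}_\rho$ is ambient isotopic to $K$ for all small $\rho>0$.
\end{itemize}
Hence $K$ is weakly algebraic.
\end{theorem}

Condition (b) says that the Pontryagin--Thom class of $K$ in $\pi_{n-1}(MO(k))$ vanishes. Unlike (a), it does not imply that $K$ has a nowhere vanishing normal field. For odd $k\geq 3$ the group is finite, so the split union of a suitable number of copies of any $K$ is weakly algebraic.

The corresponding global question goes back to Nash \cite{nash}: which submanifolds of $\R^n$ can be moved onto non-singular algebraic sets? For compact submanifolds Akbulut and King needed one extra dimension \cite{ak:nash}, which Banecki has recently removed \cite{banecki}. In the non-compact case there is an obvious necessary condition. We call $M\subset\R^n$ \textit{tame} if some diffeomorphism from $\R^n$ to the open ball carries $M$ onto the interior of a compact neat submanifold of $B^n$. Tame hypersurfaces can be made algebraic by work of Calcut and King \cite{ck}. The interior of any compact manifold is diffeomorphic to a non-singular algebraic set \cite{ak:isolated}, but that result does not control the embedding. Our construction determines all knot types of non-singular real algebraic sets in codimension at least three.

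\begin{theorem}\label{thm:noncompact}
Let $M\subset\R^n$ be a properly embedded smooth submanifold without boundary, of dimension at least two. Suppose that $M$ has codimension at least three, or is orientable of codimension two. Then there is a diffeomorphism of $\R^n$ that carries $M$ onto a non-singular real algebraic set if and only if $M$ is tame.
\end{theorem}

One might hope that in Theorem \ref{thm:links} it is enough for $K$ to bound abstractly. This is false.

\begin{theorem}\label{thm:obstruction}
Let $K\subset S^{n-1}$ be weakly algebraic of codimension $k$, with normal bundle $\nu$. Then $\langle e(\nu)\,P(\nu),[K]\rangle=0$ for every polynomial $P$ in the Pontryagin classes of degree $n-1-2k$. Here the Euler class and the fundamental class have twisted coefficients.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] A closed connected surface in $S^4$ is weakly algebraic if and only if its normal Euler number is zero.
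\item[(ii)] If $\dim K\geq1$ and $n\geq2\dim K+2$, then $K\subset S^{n-1}$ is weakly algebraic if and only if it bounds an abstract compact manifold.
\end{itemize}
\end{corollary}

A Klein bottle in $S^4$ with normal Euler number $4$ shows that the bound in (ii) cannot be lowered in general.

We obtain $K$ as the intersection of a closed algebraic manifold $Z\subset\R^{n-1}\times\R$, which contains a null-cobordism $W$ of $K$, with the graph of a rational function $\tau(\,\cdot\,,t)$. The intersection has to be $K$ for small $t>0$ and empty for small $t<0$. Our function therefore stays below $W$, except along thin walls that have no real points for $t<0$. These walls cut $W$ into balls, which we then join up along a tree. Equations that are solvable for only one sign of $t$, and the removal of unwanted spheres by tubes, are ideas of Akbulut and King \cite{ak:knots}, \cite{ak:isolated}. What is new is a way of using them when $W$ does not lie in the sphere.

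The paper is organised as follows. Section \ref{sec:nbhd} collects facts about neighbourhoods of semialgebraic sets. Section \ref{sec:graphs} reduces the construction to a statement about graphs, which is proved in Sections \ref{sec:walls} and \ref{sec:openings}. Theorems \ref{thm:links} and \ref{thm:noncompact} are proved in Section \ref{sec:proofs}. Section \ref{sec:euler} contains the obstruction and the proof of Corollary \ref{cor}.

\section{Neighbourhoods of semialgebraic sets}\label{sec:nbhd}

Let $X$ be a compact semialgebraic set with finitely many semialgebraic subsets and a continuous semialgebraic function $\varphi$. Then $X$ has a semialgebraic triangulation in which the subsets are unions of open simplices and $\varphi$ is affine on each simplex. The PL type of $X$ and of finitely many closed subsets does not depend on the triangulation. For a compact Nash manifold with boundary it is the type of a smooth triangulation. For these facts see \cite{sy}, \cite{shiota:nash} and \cite[Chapters II and III]{shiota:geometry}.

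We can therefore speak of balls, collapses and regular neighbourhoods of semialgebraic sets, and use the standard theory \cite[Chapter 3]{rs}. Regular neighbourhoods in the interior of a manifold are unique up to ambient isotopy. If $X$ collapses onto $Y$, a regular neighbourhood of $X$ is also one of $Y$. A regular neighbourhood of a ball in an $m$-manifold is an $m$-ball. All homeomorphisms below are semialgebraic.

\begin{lemma}\label{lem:shrink}
Let $X$ be a compact semialgebraic set and let $u:X\times(0,\epsilon_0]\to\R$ be continuous, semialgebraic and strictly decreasing in the second variable. Put $N_\epsilon=\{u(\,\cdot\,,\epsilon)\leq0\}$ and $B=\bigcap_\epsilon N_\epsilon$. Fix finitely many semialgebraic sets $S\subset X$. Then the following hold for all small $\epsilon$.
\begin{itemize}
\item[(i)] $N_\epsilon$ is a regular neighbourhood of $B$, compatible with the sets $S$, with frontier $\{u(\,\cdot\,,\epsilon)=0\}$. If $S$ is closed and contains $B$, then $S\cup N_\epsilon$ collapses onto $S$.
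\item[(ii)] $S\setminus N_\epsilon$ is homeomorphic to $S\setminus B$.
\item[(iii)] If $S$ is a closed subset of $X\setminus B$ homeomorphic to $\R^e$, then $S\cap\{u(\,\cdot\,,\epsilon)\geq0\}$ is an $e$-ball.
\item[(iv)] If $S$ is a Nash manifold and $u$ is a Nash function with $\partial u/\partial\epsilon<0$, then $0$ is a regular value of $u(\,\cdot\,,\epsilon)$ on $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi(z)$ be the infimum of those $\epsilon$ with $z\in N_\epsilon$, and let $\varphi(z)=\epsilon_0$ if there are none. For $0<\epsilon<\epsilon_0$ we have $\{\varphi\leq\epsilon\}=N_\epsilon$ and $\{\varphi<\epsilon\}=\{u(\,\cdot\,,\epsilon)<0\}$. Hence $\varphi$ is continuous and semialgebraic, with zero set $B$.

Triangulate $\varphi$, and let $\epsilon'$ be smaller than its positive values at the vertices. For $\epsilon<\epsilon'$ the set $N_\epsilon$ is a derived neighbourhood of $B$, and $\{0<\varphi\leq\epsilon'\}$ is a product with $(0,\epsilon']$, compatibly with the open simplices. This gives (i) and (ii).

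In (iii), $\varphi$ extends by zero to the one-point compactification of $S$, which is a sphere. By (i) the set $\{\varphi\leq\epsilon\}$ is a ball in this sphere, and so is the closure of its complement. Statement (iv) holds because the projection from $\{u=0\}\subset S\times(0,\epsilon_0)$ to the second factor has finitely many critical values.
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $O$ be a compact PL manifold whose boundary is the union of two submanifolds $\Phi$ and $\Phi'$ that meet along their common boundary. Let $Y$ be a derived neighbourhood in $O$ of a subpolyhedron $F\subset\Phi$, in a triangulation containing $\Phi$ and $\Phi'$ as subcomplexes. Then $O$ collapses onto $\Phi'\cup\overline{O\setminus Y}$.
\end{lemma}

\begin{proof}
The set $Y$ is the union of the dual cells $A^*$ of the simplices $A$ of $F$. Each $A^*$ is a ball, and $A^*\cap\Phi$ is a ball of one dimension less in its boundary. Collapse the cells $A^*$ across these faces in order of increasing dimension of $A$.
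\end{proof}

We say that a property holds \textit{for $\epsilon_1\gg\dots\gg\epsilon_r$} if it holds for all sufficiently small $\epsilon_1>0$, all $\epsilon_2>0$ that are sufficiently small in terms of $\epsilon_1$, and so on.

\begin{lemma}\label{lem:powers}
Suppose that a semialgebraic property holds for $\epsilon_1\gg\dots\gg\epsilon_r$. Then there are positive integers $e_1,\dots,e_r$, of any prescribed parities, such that it holds at $(t^{e_1},\dots,t^{e_r})$ for all small $t>0$.
\end{lemma}

\begin{proof}
The condition that the property holds for $\epsilon_{j+1}\gg\dots\gg\epsilon_r$ is a semialgebraic condition on $(\epsilon_1,\dots,\epsilon_j)$. Once $e_1,\dots,e_{j-1}$ are chosen, the permitted upper bound for $\epsilon_j$ is therefore a positive semialgebraic function of small $t>0$. It exceeds $t^{e_j}$ for every large $e_j$ and small $t$.
\end{proof}

\section{Knots as intersections with graphs}\label{sec:graphs}

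Let $N=n-1$. We write $(x,s)$ for points of $\R^N\times\R$ and $\pi(x,s)=x$, and we call the fibres of $\pi$ vertical lines. Functions of $x$ are also regarded as functions on $\R^N\times\R$. We need two known results.

\begin{theorem}[Banecki \cite{banecki}]\label{thm:banecki}
Every closed smooth submanifold of a Euclidean space can be moved, by an arbitrarily $C^\infty$-small isotopy, onto a non-singular real algebraic subset of the same space.
\end{theorem}

\begin{theorem}[Hudson \cite{hudson}]\label{thm:hudson}
Let $L\subset\R^N$ be a closed smooth submanifold of codimension at least three. Let $P\subset\R^N\times[0,1]$ be a neat submanifold diffeomorphic to $L\times[0,1]$, with one end equal to $L\times\{1\}$ and the other in $\R^N\times\{0\}$. Then an ambient isotopy fixed on $\R^N\times\{1\}$ carries $P$ onto $L\times[0,1]$.
\end{theorem}

\begin{definition}
A compact non-singular algebraic set $Z\subset\R^N\times\R$ of pure dimension $m$, with $2\leq m\leq N-1$, is \textit{admissible} if
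\begin{itemize}
\item[(Z1)] $s>1$ on $Z$, the function $s|_Z$ has no critical values in $[2,3]$, and every component of $W=Z\cap\{s\leq2\}$ has non-empty boundary,
\item[(Z2)] $\pi$ is a finite map on the complex Zariski closure $Z_\C$, and the points of $Z$ that share their vertical line with another point of $Z$ form a set of dimension less than $m$.
\end{itemize}
Put $L=Z\cap\{s=3\}$. A smooth function $h<3$ on $\R^N$ is \textit{good} if its graph is transverse to $Z$ and $Z\cap\{h\leq s\leq3\}$ is diffeomorphic to $L\times[0,1]$, with $L$ corresponding to $L\times\{1\}$.
\end{definition}

For $K$ as in Theorem \ref{thm:links}, we remove from the sphere a point that is not on $K$ and, in case (a), not on the submanifold bounded by $K$. This identifies the rest of $B^n$ with the half-space $H=\R^N\times[0,\infty)$.

\begin{lemma}\label{lem:model}
Let $K\subset\R^N$ satisfy (a) or (b), with $\dim K\geq1$. Let $\overline M\subset H$ be any compact neat submanifold with boundary $K$. Then there is an admissible $Z$ such that for every good function $h$
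\begin{itemize}
\item $\pi(Z\cap\{s=h\})$ is ambient isotopic to $K$,
\item the pair $(\{s\geq h\},Z\cap\{s\geq h\})$ is diffeomorphic to $(H,\overline M)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W_0$ be the manifold given by (a) or (b), with its closed components discarded. Place it in $\R^N\times(1,3]$ with boundary $K\times\{3\}$, so that $s$ has no critical values in $[2,3]$. In case (a) we do this as the graph of a function on $W_0\subset\R^N$. Attach a copy of $\overline M$ above the level $s=3$, smooth the result above that level, and apply Theorem \ref{thm:banecki}. We obtain a set $Z$ that satisfies (Z1), of dimension $m=N+1-k$.

Next apply a small generic shear $(x,s)\mapsto(x+sv,s)$. By Noether normalisation, $\pi$ becomes finite on $Z_\C$. Fix a smooth point on each component of $Z_\C$. The lines that join such a point to other points of $Z_\C$, or are tangent there, sweep out a set of dimension at most $m+1\leq N$. A generic vertical direction avoids them, so $\pi$ is an embedding over a neighbourhood of the images of these points. This gives (Z2). In case (a), $\pi$ is still an embedding on $Z\cap\{s\leq3\}$.

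Let $h$ be good. Identify $\{h\leq s\leq3\}$ with $\R^N\times[0,1]$ by rescaling the vertical lines, and let $P$ be the part of $Z$ in it. It remains to show that a diffeomorphism fixed on $\R^N\times\{1\}$ carries $P$ onto $\pi(L)\times[0,1]$. In case (b) this is Theorem \ref{thm:hudson}. In case (a), $P$ is the graph of a function on the embedded manifold $\pi(P)\cong L\times[0,1]$. The linear homotopy from this function to the product coordinate moves $P$, through neat submanifolds, to the trace of an isotopy. The isotopy extension theorem finishes the proof.
\end{proof}

The core of the paper is the following statement.

\begin{proposition}\label{prop:main}
Let $Z$ be admissible. Then there are $\epsilon>0$ and a rational function $\tau(x,t)$ on $\R^N\times\R$, regular for $t\neq0$, such that
\begin{itemize}
\item[(i)] $\tau<1$ for $-\epsilon<t<0$,
\item[(ii)] $\tau(\,\cdot\,,t)$ is good and $-1<\tau<2$ for $0<t<\epsilon$,
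\item[(iii)] $\tau$ is regular at some point $(x_*,0)$, and $v^q\tau(x,1/v)$ is regular on $\R^N\times\{0\}$ for some integer $q$.
\end{itemize}
\end{proposition}

\section{Cutting a cobordism into balls}\label{sec:walls}

From now on $Z$ is a fixed admissible set.

\begin{lemma}\label{lem:cells}
There are algebraic sets $\emptyset=X_{-1}\subset X_0\subset\dots\subset X_N=\R^N$ such that every component of $X_d\setminus X_{d-1}$ is homeomorphic to $\R^d$. Over each component, $Z$ is a finite disjoint union of graphs of continuous semialgebraic functions, on each of which $s-2$ has constant sign.
\end{lemma}

\begin{proof}
A cylindrical decomposition adapted to $Z$ and $s-2$ gives a finite semialgebraic partition of $\R^N$ over whose parts $Z$ has the stated form. After a linear change of coordinates, the polynomials that describe this partition belong to a stratifying family \cite[Section 9.1]{bcr}. For such a family, every non-empty set defined by a sign condition is homeomorphic to some $\R^d$, and its closure is obtained by adding such sets of lower dimension. It also lies in the common zero set of $N-d$ members of the family, each monic in its last variable and with distinct last variables. That zero set has dimension at most $d$ and is a union of strata. Hence the union $X_d$ of the strata of dimension at most $d$ is algebraic.
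\end{proof}

We call the graphs that lie in $W$ \textit{cells}. A cell is \textit{inner} if $s<2$ on it, and a \textit{boundary cell} otherwise. Let $W_d=W\cap\pi^{-1}(X_d)$, so that the $d$-cells are the components of $W_d\setminus W_{d-1}$. We have $W_m=W$ and $\partial W\subset W_{m-1}$. By (Z2), at most one point of $Z$ lies over any point outside $X_{m-1}$.

Choose polynomials $a_d\geq0$ with zero sets $X_d$. Let $\Psi_{-1}=\tau_{-1}=0$. For $0\leq d\leq m-1$ and positive parameters $t_d,\delta_d,\eta_d$ define
\begin{align}
\Psi_d&=\Psi_{d-1}+\frac{t_d}{a_d+t_d^2},\label{eq:psi}\\
\tau_d&=\tau_{d-1}+\frac{\eta_d}{\eta_d+(\Psi_d-1)^2}\,(2-\delta_d-\tau_{d-1})+\eta_d.\label{eq:tau}
\end{align}
Thus $\tau_d$ is obtained from $\tau_{d-1}$ by raising a thin wall of height about $2-\delta_d$ along $\{\Psi_d=1\}$. Note that $\Psi_d>1$ on $X_d$ if $t_d<1$.

We always take $\eta_d<\delta_d$ and $\sup\tau_{d-1}<2-\delta_d$, so that $0<\tau_d$ and $\sup\tau_d<2$. We also take $t_d<1/2$. Then Lemma \ref{lem:shrink} applies to the following two families of subsets of $Z$.
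\begin{itemize}
\item[(F1)] The sets $\{\Psi_d\geq1\}=\{(1-\Psi_{d-1})(a_d+t_d^2)-t_d\leq0\}$, with parameter $t_d$. Their intersection is $\{\Psi_{d-1}\geq1\}\cup\{a_d=0\}$.
\item[(F2)] The sets $R_d=\{s\leq\tau_d\}$, with parameter $\eta_d$. Their intersection is
\[B_d=R_{d-1}\cup\{\Psi_d=1,\ s\leq2-\delta_d\}.\]
\end{itemize}

\begin{lemma}\label{lem:balls}
For $t_0\gg\delta_0\gg\eta_0\gg t_1\gg\dots\gg\eta_{m-1}$, the set $U=Z\cap\{s\geq\tau_{m-1}\}$ is the disjoint union of a manifold $U_0\supset Z\cap\{s\geq2\}$ and of $m$-balls $D_\sigma$, one for every inner cell $\sigma$. The manifold $U_0\cap\{s\leq3\}$ is PL homeomorphic to $L\times[0,1]$, with $L$ as one end. Finitely many points of $\sigma$, given in advance, lie in the interior of $D_\sigma$.
\end{lemma}

\begin{proof}
Let $O_d=W\cap\{\Psi_d\leq1,\ s\geq\tau_d\}$. By Lemma \ref{lem:shrink}(iv) the hypersurfaces $\{s=2\}$, $\{\Psi_d=1\}$ and $\{s=\tau_d\}$ of $Z$ are smooth and in general position, so $O_d$ is a manifold with corners. We prove three statements by induction on $d$.
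\begin{itemize}
\item[(1)] For every inner cell $\sigma$ of dimension at most $d$ there is a component $D_\sigma^d$ of $Z\cap\{s\geq\tau_d\}$ that is an $m$-ball in $\{\Psi_d>1,\ s<2\}$. These balls are distinct.
\item[(2)] The union $T_d$ of $R_d$, $O_d$ and these balls is obtained from $W$ by collapses and expansions inside $W$.
\item[(3)] For every inner cell $\sigma$ of dimension $e>d$, the set $\sigma\cap\{\Psi_d<1,\ s>\tau_d\}$ is homeomorphic to $\R^e$. If $e=d+1$, then $\sigma\cap O_d$ is a ball that does not meet $\{\Psi_d=1\}$.
\end{itemize}
For $d=-1$ we have $R_{-1}=\emptyset$ and $O_{-1}=W$, and the statements are clear. Assume them for $d-1$ and write $O=O_{d-1}$.

\textit{Choice of $t_d$.} The boundary of $O$ is the union of
\[\Phi=O\cap(\{s=2\}\cup\{\Psi_{d-1}=1\})\qquad\text{and}\qquad\Phi'=O\cap\{s=\tau_{d-1}\}.\]
By (F1), the set $O\cap\{\Psi_d\geq1\}$ is a regular neighbourhood in $O$ of $O\cap(\{\Psi_{d-1}=1\}\cup W_d)$. By (3), the latter set is the disjoint union of a subset $F$ of $\Phi$ and of the balls $\sigma\cap O$, where $\sigma$ runs over the inner $d$-cells. These balls miss $\Phi$. So for small $t_d$ the set $O\cap\{\Psi_d\geq1\}$ is the disjoint union of a regular neighbourhood $Y$ of $F$ and of $m$-balls $D'_\sigma$ that miss $\Phi$.

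The manifold $O$ meets the other pieces of $T_{d-1}$ only in $\Phi'$. By Lemma \ref{lem:boundary}, $T_{d-1}$ collapses onto the union $T'$ of $R_{d-1}$, $O\cap\{\Psi_d\leq1\}$, the old balls $D_\sigma^{d-1}$ and the new balls $D'_\sigma$.

\textit{Choice of $\delta_d$.} For an inner $(d+1)$-cell $\sigma$, the set $\overline\sigma\setminus\sigma$ lies in $W_d$, where $\Psi_d>1$. Hence $\sigma\cap\{\Psi_d=1\}$ is compact. Choose $\delta_d$ so small that $s<2-\delta_d$ on these sets and on the new balls.

The boundary of each old or new ball is then contained in $B_d$. Its interior misses $B_d$, because $\Psi_d>1$ and $s>\tau_{d-1}$ there. Moreover $B_d\subset T'$.

\textit{Choice of $\eta_d$.} Apply Lemma \ref{lem:shrink} to (F2). By (iii), the part of each old or new ball in $\{s\geq\tau_d\}$ is again a ball. This defines the balls $D_\sigma^d$ and proves (1). We have $T_d=T'\cup R_d$, which collapses onto $T'$ by (i). This proves (2).

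Let $\sigma$ be an inner cell of dimension $e>d$. Applying (ii) to (F1) shows that
\[\sigma'=\sigma\cap\{\Psi_d<1,\ s>\tau_{d-1}\}\]
is homeomorphic to $\sigma\cap\{\Psi_{d-1}<1,\ s>\tau_{d-1}\}$, and hence to $\R^e$. The set $\sigma'$ misses $B_d$, so (ii) applied to (F2) gives the first part of (3). If $e=d+1$, then $\sigma\cap\{\Psi_d=1\}\subset B_d$ by the choice of $\delta_d$. Hence $\sigma'$ is closed in $Z\setminus B_d$, and $\sigma\cap O_d=\sigma'\cap\{s\geq\tau_d\}$ is a ball by (iii). This completes the induction.

For $d=m-1$, the set $O_d$ misses $W_{m-1}$. By (3) it is the union of the balls $D_\sigma=\sigma\cap O_{m-1}$, where $\sigma$ runs over the $m$-cells. These balls miss $\{\Psi_{m-1}=1\}$, so they are components of $U$. For the other inner cells put $D_\sigma=D_\sigma^{m-1}$, and let $U_0$ be the rest of $U$.

Then $T_{m-1}$ is the closure of $Z\setminus U_0$ and is an $m$-manifold. By (2), its regular neighbourhood is ambient isotopic to that of $W$ inside $Z\cap\{s<3\}$. Since $s$ has no critical values in $[2,3]$, it follows that $U_0\cap\{s\leq3\}$ is a product.

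Finally, at a fixed point $x$ the values $\tau_d(x)$ are as small as we like, and so is $\Psi_{d-1}(x)$ if $x\notin X_{d-1}$. A given point of an inner $d$-cell $\sigma$ therefore lies in the interior of $D'_\sigma$, or of $O_{m-1}$ if $d=m$. It is not removed at any later step.
\end{proof}

\section{Openings in the walls}\label{sec:openings}

We now join the balls $D_\sigma$ to $U_0$ by digging along algebraic curves. A curve through a point of $\sigma$ crosses the surrounding wall twice, and opening both crossings would in general create a cycle. To open only one, we lower the wall so that its top passes through $Z$ between the two crossings.

\begin{lemma}\label{lem:curve}
Let $z\in W_{m-1}$. There is a real algebraic curve $C\subset\R^N$ with $C\cap X_{m-1}$ finite, which near $\pi(z)$ is non-singular and is the diffeomorphic image of a smooth arc in $Z$ through $z$. We may require that the arc is not tangent to a given hyperplane of $T_zZ$, and that $C$ meets finitely many given curves in finite sets.
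\end{lemma}

\begin{proof}
Let $\Lambda$ be a generic real affine subspace of codimension $m-1$ through $z$. Then $Z_\C\cap\Lambda_\C$ is a curve that is smooth at $z$, with a generic tangent direction. As $m\geq2$, this direction is not vertical, and $\Lambda$ meets the vertical line through $z$ only in $z$.

The curve meets any given subvariety of $Z_\C$ of dimension at most $m-1$ in a finite set. By (Z2) this applies to the preimages of the complex Zariski closures of $X_{m-1}$ and of the given curves. The finite map $\pi$ takes our curve onto an algebraic curve, and is an isomorphism over a neighbourhood of $\pi(z)$. Let $C$ be the set of real points of the image.
\end{proof}

Consider the inner cells of dimension less than $m$ and the boundary cells of dimension $m-1$. For each such cell $\sigma$ choose a point $z_\sigma\in\sigma$ and a curve $C_\sigma$ as in Lemma \ref{lem:curve}, so that different curves meet in finite sets. If $\dim\sigma=m-1$, choose $z_\sigma$ where $\sigma$ is smooth, and make the arc transverse to $\sigma$. Each of the two half-arcs at $z_\sigma$ lies, near $z_\sigma$, either in an $m$-cell or in $\{s>2\}$.

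Form a graph whose vertices are the inner cells and one further vertex, the root. Every half-arc at $z_\sigma$ that lies in an $m$-cell $\sigma'$ gives an edge. It joins $\sigma'$ to $\sigma$ if $\sigma$ is inner, and to the root otherwise.

This graph is connected. Every inner cell of dimension less than $m$ is joined to an $m$-cell. An $(m-1)$-cell is locally two-sided in $Z$, so the adjacent $m$-cells are the same along its whole length, and our edges reach all of them. By (Z1), every $m$-cell can be connected to $\partial W$ by a path in $W\setminus W_{m-2}$.

Fix a spanning tree, and call a half-arc \textit{chosen} if its edge belongs to the tree. Let $\widetilde C_\sigma=Z\cap\pi^{-1}(C_\sigma)$, and let $Q_\sigma$ be the finite set of its points over $X_{m-1}$. By a \textit{half-branch} we mean a half-branch of $\widetilde C_\sigma$ at a point of $Q_\sigma$. On each half-branch either $s<2$ or $s>2$. Only one point of $Z$ lies over a point outside $X_{m-1}$, so the only half-branches over $\pi(z_\sigma)$ are the two half-arcs at $z_\sigma$.

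\begin{lemma}\label{lem:odd}
There is a polynomial $p_\sigma(x)$ such that $f_\sigma=s\,(1+p_\sigma^2)$ satisfies $f_\sigma>2$ on the chosen half-arcs at $z_\sigma$, and $f_\sigma<2$ on every other half-branch on which $s<2$.
\end{lemma}

\begin{proof}
If no half-arc at $z_\sigma$ is chosen, take $p_\sigma=0$. Otherwise we prescribe finitely many jets of $p_\sigma$.

If all half-arcs at $z_\sigma$ that lie in $W$ are chosen, let $p_\sigma(\pi(z_\sigma))=1$. Then $f_\sigma(z_\sigma)>2$, because $s>1$. In the remaining case $\sigma$ is inner and exactly one half-arc is chosen. Let
\[p_\sigma(\pi(z_\sigma))=\sqrt{2/s(z_\sigma)-1}>0,\]
so that $f_\sigma(z_\sigma)=2$. Prescribe the derivative of $p_\sigma$ along $C_\sigma$ so that $f_\sigma$ has positive derivative in the chosen direction.

At the other points of $C_\sigma\cap X_{m-1}$ let $p_\sigma$ vanish to high order. On a half-branch over such a point on which $s<2$, the function $2-s$ is bounded below by a power of the distance from $x$ to that point. Hence $f_\sigma<2$ there.
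\end{proof}

\begin{lemma}\label{lem:intervals}
Let $f=s$ or $f=f_\sigma$. For $t_0\gg\delta_0\gg\eta_0\gg\dots\gg\eta_{m-1}$, the set $\widetilde C_\sigma\cap\{f\leq\tau_{m-1}\}$ consists of one closed interval inside each half-branch on which $f<2$. Equality holds exactly at the endpoints.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:shrink}(i) on $\widetilde C_\sigma$ to (F1), and to (F2) with $f$ in place of $s$. By induction on $d$, the set $\{\Psi_d=1\}$ has exactly one point on each half-branch that starts over $X_d$, and no other points. We claim that $\{f\leq\tau_d\}$ consists of one interval around each of these points at which $f<2$.

This set is a regular neighbourhood of $\{f\leq\tau_{d-1}\}\cup\{\Psi_d=1,\ f\leq2-\delta_d\}$. On a half-branch that starts over $X_{d-1}$, the point of $\{\Psi_d=1\}$ tends to that of $\{\Psi_{d-1}=1\}$ as $t_d\to0$. If $f<2$ there, it lies in the interval that is already present. On a half-branch that starts over $X_d\setminus X_{d-1}$ and has $f<2$, the point gives one new interval once $\delta_d$ is small. Nothing is added where $f>2$.
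\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Choose polynomials $b_\sigma\geq0$ with zero sets $C_\sigma$. For one more parameter $\kappa>0$ define
\begin{equation}\label{eq:final}
\tau=\tau_{m-1}\left(1+\sum_\sigma\frac{\kappa\,p_\sigma^2}{\kappa+b_\sigma}\right)^{-1}-\kappa .
\end{equation}
We first take $t_0\gg\dots\gg\eta_{m-1}\gg\kappa$ and show that $\tau$ is good. We may assume that $\tau_{m-1}<1$ at the finitely many points where two curves $C_\sigma$ meet.

The function $\tau$ has negative derivative in $\kappa$. By Lemma \ref{lem:shrink} its graph is transverse to $Z$, and $U'=Z\cap\{s\geq\tau\}$ is a regular neighbourhood of
\[U\cup\bigcup_\sigma\left(\widetilde C_\sigma\cap\{f_\sigma\geq\tau_{m-1}\}\right).\]
Lemmas \ref{lem:odd} and \ref{lem:intervals} describe this set. On a chosen half-arc, the whole interval $\{s\leq\tau_{m-1}\}$ is added to $U$. On any other half-branch, at most two disjoint end segments of that interval are added, each meeting $U$ in one endpoint. The intervals on different half-branches are disjoint.

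The inner end of a chosen interval is connected in $U$ to $z_\sigma$. Its outer end is connected in $U$ to a fixed point of the $m$-cell $\sigma'$ that contains the half-arc. By Lemma \ref{lem:balls}, the interval joins $D_{\sigma'}$ to $D_\sigma$, or to $U_0$ if $\sigma$ is a boundary cell.

The balls are therefore attached to $U_0$ in the pattern of the spanning tree. Collapse first the end segments, and then the balls and intervals, starting from the leaves. We find that $U'$ is a regular neighbourhood of the manifold $U_0$. Hence $U'\cap\{s\leq3\}$ is PL homeomorphic to $L\times[0,1]$, with $L$ as one end. A smoothing of such a PL product is a smooth product, because concordant smoothings are isotopic \cite[Part I, Theorem 4.1]{hm}. So $\tau$ is good, and clearly $-1<\tau<2$.

Transversality and these inequalities are semialgebraic conditions on the parameters. So is the PL type of the pair $(U'\cap\{s\leq3\},L)$, by Hardt's triviality theorem \cite[Theorem 9.3.2]{bcr}. By Lemma \ref{lem:powers} we can substitute odd powers of $t$ for the $t_d$, and even powers of $t$ for the $\delta_d$, the $\eta_d$ and $\kappa$, so that (ii) holds. All denominators in Equations (\ref{eq:psi}), (\ref{eq:tau}) and (\ref{eq:final}) are then positive for $t\neq0$.

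For $t<0$ all $\Psi_d$ are negative, so the fraction in Equation (\ref{eq:tau}) is less than $\eta_d$. For small $t<0$ this gives $0<\tau_d\leq\tau_{d-1}+3\eta_d$, which proves (i).

If $x_*$ lies outside $X_{m-1}$ and all $C_\sigma$, then no denominator vanishes at $(x_*,0)$. Finally, with $v=1/t$ the fractions
\[\frac{t_d}{a_d+t_d^2},\qquad\frac{\eta_d}{\eta_d+(\Psi_d-1)^2},\qquad\frac{\kappa}{\kappa+b_\sigma}\]
are regular at $v=0$. Thus $\tau$ is a polynomial in $t$ whose coefficients are regular at $v=0$. This proves (iii).
\end{proof}

\section{Weakly algebraic links and algebraic manifolds}\label{sec:proofs}

Let $Z$ be as in Lemma \ref{lem:model} and $\tau$ as in Proposition \ref{prop:main}. Translate $\R^N$ so that $x_*=0$, and fix a closed ball $\mathcal B$ with $\pi(Z)$ in its interior. We make two observations.

First, the minimum over $Z$ of $|s-\tau|+|d(s-\tau)|$ is a positive semialgebraic function of $t\in(0,\epsilon)$. After decreasing $\epsilon$, there is therefore an integer $\mu$ with the following property.
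\begin{itemize}
\item[($*$)] For $0<t<\epsilon$, every function within $t^\mu$ of $\tau(\,\cdot\,,t)$ in $C^1(\mathcal B)$ agrees on $\mathcal B$ with a good function.
\end{itemize}
Indeed, all functions on the segment between the two have graphs transverse to $Z$.

Second, by (Z2) there is a real polynomial $G(x,s)$, monic in $s$ of some degree $r$, that vanishes on $Z$. Suppose that $x$ and $\sigma$ are rational functions such that $x$ and $1/\sigma$ are regular at a point where $1/\sigma=0$. Then $\sigma^{-r}G(x,\sigma)$ is regular there and takes the value $1$. Such a point is not in the Zariski closure of $\{(x,\sigma)\in Z\}$.

\subsection{The proof of Theorem \ref{thm:links}}

If $\dim K=0$, then $K$ consists of an even number of points and we take a union of lines. Otherwise we use $Z$ and $\tau$ as above, with any choice of $\overline M$. For $(y,t)\in\R^N\times\R$ with $t\neq0$ put
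\[x=\frac{ty}{t^4+|y|^2},\qquad\sigma=\tau(x,t)-\left(\frac{|y|^2}{t^4}\right)^{j},\]
where $2j>\mu$, and define
\[V=\{0\}\cup\{(y,t):t\neq0,\ (x,\sigma)\in Z\}.\]

The set $V$ is Zariski closed in $\{t\neq0\}$. At a point $(y,0)$ with $y\neq0$, the function $x$ is regular and equal to $x_*=0$. Hence $\tau(x,t)$ is regular there, and $1/\sigma$ is regular and zero. By the second observation, $V$ is algebraic.

For $-\epsilon<t<0$ we have $\sigma<1$, so $V$ has no points there. Now let $t>0$ be small and put $\xi=y/t^3$. Then
\[x=\frac{\xi}{1+t^2|\xi|^2},\qquad\sigma=\tau(x,t)-(t|\xi|)^{2j}.\]
If $t|\xi|\geq1$, then again $\sigma<1$. On the ball $t|\xi|<1$, the map $\xi\mapsto x$ is a diffeomorphism onto a ball that contains $\mathcal B$. As a function of $x$, the term $(t|\xi|)^{2j}$ is $O(t^{2j})$ in $C^1(\mathcal B)$. By ($*$) and Lemma \ref{lem:model}, the slice of $V$ at height $t$ is cut out transversely and is isotopic to $K$. In particular, the points of $V\setminus\{0\}$ near the origin are non-singular of codimension $k$, and they satisfy $|y|=O(t^3)$.

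It remains to compare slices with spheres. Along any semialgebraic arc in $V$ that leaves the origin, $t$ is initially increasing and $|y|$ is non-decreasing. By the curve selection lemma, the functions $t^2+\lambda|y|^2$ with $\lambda\in[0,1]$ have no critical points on $V\setminus\{0\}$ in some common neighbourhood of the origin. Their level sets in $\{t>0\}$ are graphs over the $y$-coordinates. As $\lambda$ varies they give an isotopy from a slice of $V$ to $V\cap S^{n-1}_\rho$. Replacing $V$ by its mirror image if necessary, we obtain $K$.\qed

\subsection{The proof of Theorem \ref{thm:noncompact}}

A non-singular algebraic set is transverse to all large spheres, and is therefore tame. Conversely, let $M$ be the interior of $\overline M\subset B^n$ and put $K=\partial\overline M$. If $K$ is empty we apply Theorem \ref{thm:banecki}. Otherwise $K$ satisfies (b), or it is orientable of codimension two, in which case it has a Seifert manifold and satisfies (a). Take $Z$ as in Lemma \ref{lem:model} for this $\overline M$. For a large odd integer $j$ put
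\[\sigma(x,u)=\tau\Bigl(x,\frac{\epsilon}{4u}\Bigr)+u^{-j},\qquad M'=\{(x,u)\in\R^N\times\R:u\neq0,\ (x,\sigma)\in Z\}.\]
By Proposition \ref{prop:main}(iii), for $j>q$ the function $1/\sigma$ is regular and zero along $\{u=0\}$. So $M'$ is algebraic. It is contained in $\mathcal B\times\R$.

Let $c=(\epsilon/8)^\mu$ and define $u_1>0$ by $u_1^{-j}=c$. For large $j$ we have $1<u_1<2$, and the following hold for $x\in\mathcal B$.
\begin{itemize}
\item If $u\leq-1/2$, then $\sigma<1$. So $M'$ has no points there.
\item If $0<|u|\leq1/2$, then $|\tau|$ is at most a constant times $|u|^{-q}$, so $|\sigma|>\max_Zs$. Again $M'$ has no points there.
\item If $1/2\leq u\leq u_1$, then the $u$-derivative of the first term of $\sigma$ is bounded independently of $j$. That of the second term is at most $-jc/2$. Hence $\partial\sigma/\partial u<0$.
\item If $u\geq u_1$, then $u^{-j}\leq(\epsilon/4u)^\mu$. By ($*$), $\sigma(\,\cdot\,,u)$ is good.
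\end{itemize}
Thus $(x,u)\mapsto(x,\sigma)$ is transverse to $Z$ along $M'$, and $M'$ is non-singular.

On $\mathcal B\times[1/2,u_1]$ this map is a diffeomorphism onto a region that contains all of $Z$ above the graph of $\sigma(\,\cdot\,,u_1)$. By Lemma \ref{lem:model}, the pair $(\{u\leq u_1\},M'\cap\{u\leq u_1\})$ is diffeomorphic to $(H,\overline M)$. For $u\geq u_1$ the set $M'$ is the trace of an isotopy, so it only adds an open collar to this pair. Hence $(\R^n,M')$ is diffeomorphic to $(\R^n,M)$.\qed

\section{The normal Euler number}\label{sec:euler}

The obstruction comes from the complex points of $V$. Characteristic classes of complexifications have been used for other real algebraic problems in \cite{bbk}, \cite{ak:transcendental} and \cite{benoist}.

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Let $K=V\cap S$, where $S$ is a small sphere about the origin. Let $V_\C\subset\C^n$ be the union of the components of codimension $k$ of the complex Zariski closure of $V$. It is smooth along $K$, and its real points near $S$ are those of $V$.

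Let $g:Y\to V_\C\subset\C^n$ be a resolution of singularities that is an isomorphism over the smooth part. Let $\gamma\in H^{n-1-2k}(Y;\mathbb Z)$ be obtained from $P$ by replacing each $p_i$ by $(-1)^ic_{2i}(-TY)$. The map $g$ is proper, and
\[g_*\gamma\in H^{n-1}(\C^n;\mathbb Z)=0.\]

Over a small neighbourhood of $S$ in $\C^n$, the map $g$ is an embedding. Its normal bundle is stably $-TY$ and restricts to $\nu\otimes\C$ on $K$. In this neighbourhood $g_*\gamma$ is the image of the product of $\gamma$ with the Thom class, and $\gamma|_K=P(\nu)$.

The sphere $S$ meets $V_\C$ cleanly along $K$, with normal bundle $\nu\subset\nu\otimes\C$ and excess bundle $i\nu\cong\nu$. So the Thom class of $\nu\otimes\C$ restricts, up to sign, to the product of the twisted Thom class of $\nu$ with $e(\nu)$. Therefore
\[0=\langle g_*\gamma,[S]\rangle=\pm\langle e(\nu)\,P(\nu),[K]\rangle.\qedhere\]
\end{proof}

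\begin{proof}[Proof of Corollary \ref{cor}]
(i) The condition is necessary by Theorem \ref{thm:obstruction} with $P=1$. A closed connected surface in $S^4$ with normal Euler number zero bounds a compact $3$-manifold in $S^4$ \cite{gl}, so Theorem \ref{thm:links}(a) applies.

(ii) The condition is necessary by \cite{ak:isolated}. Let $j=\dim K$. If $j=1$ and $n=4$, we apply (a) to a Seifert surface. Otherwise $k\geq3$. As $n\geq2(j+1)$, a generic extension of the inclusion of $K$ to a null-cobordism is an immersion into $B^n$ with isolated double points. At each of them, replace two small discs by an embedded $S^j\times[0,1]$. Then (b) applies.
\end{proof}

The standard projective planes in $S^4$ have normal Euler numbers $\pm2$. The connected sum of two of the same sign is a Klein bottle, which bounds a $3$-manifold but is not weakly algebraic. On the other hand, the traceless symmetric $3\times3$ matrices with a repeated eigenvalue form an algebraic set in $\R^5$. Its link consists of one projective plane of each sign, as Theorem \ref{thm:obstruction} requires.

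Two cases are left open. If $K$ is non-orientable of codimension two and bounds only in the ball, then Hudson's theorem is not available, and our construction gives only a weakly algebraic link concordant to $K$. This is also the reason for the orientability assumption in Theorem \ref{thm:noncompact}. Secondly, we do not know in general which knots with non-zero class in $\pi_{n-1}(MO(k))$ are weakly algebraic. It would be interesting to know whether the answer depends only on this class.

\begin{thebibliography}{99}
\bibitem{ak:knots} S. Akbulut and H. King, All knots are algebraic, Comment. Math. Helv. 56 (1981), 339--351.
\bibitem{ak:isolated} S. Akbulut and H. King, The topology of real algebraic sets with isolated singularities, Ann. of Math. 113 (1981), 425--446.
\bibitem{ak:nash} S. Akbulut and H. King, On approximating submanifolds by algebraic sets and a solution to the Nash conjecture, Invent. Math. 107 (1992), 87--98.
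\bibitem{ak:transcendental} S. Akbulut and H. King, Transcendental submanifolds of $\R P^n$, Comment. Math. Helv. 80 (2005), 427--432.
\bibitem{banecki} J. Banecki, Optimal embedding dimension in the Nash--Tognoli theorem, arXiv:2605.22928.
\bibitem{bs} R. Benedetti and M. Shiota, On real algebraic links on $S^3$, Boll. Unione Mat. Ital. (8) 1-B (1998), 585--609.
\bibitem{benoist} O. Benoist, On the subvarieties with nonsingular real loci of a real algebraic variety, arXiv:2005.06424.
\bibitem{bbk} J. Bochnak, M. Buchner and W. Kucharz, Vector bundles over real algebraic varieties, $K$-Theory 3 (1989), 271--298.
\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, Real algebraic geometry, Springer, 1998.
\bibitem{bode:constructing} B. Bode, Constructing links of isolated singularities of polynomials $\R^4\to\R^2$, arXiv:1705.09255.
\bibitem{bode:semi} B. Bode, All links are semiholomorphic, arXiv:2211.12329.
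\bibitem{ck} J. S. Calcut and H. C. King, Noncompact codimension 1 real algebraic manifolds, Michigan Math. J. 52 (2004), 361--373.
\bibitem{gl} C. McA. Gordon and R. A. Litherland, On the signature of a link, Invent. Math. 47 (1978), 53--69.
\bibitem{hm} M. W. Hirsch and B. Mazur, Smoothings of piecewise linear manifolds, Ann. of Math. Studies 80, Princeton University Press, 1974.
\bibitem{hudson} J. F. P. Hudson, Concordance, isotopy, and diffeotopy, Ann. of Math. 91 (1970), 425--448.
\bibitem{milnor} J. Milnor, Singular points of complex hypersurfaces, Princeton University Press, 1968.
\bibitem{nash} J. Nash, Real algebraic manifolds, Ann. of Math. 56 (1952), 405--421.
\bibitem{rs} C. P. Rourke and B. J. Sanderson, Introduction to piecewise-linear topology, Springer, 1972.
\bibitem{shiota:nash} M. Shiota, Nash manifolds, Lecture Notes in Math. 1269, Springer, 1987.
\bibitem{shiota:geometry} M. Shiota, Geometry of subanalytic and semialgebraic sets, Birkh\"auser, 1997.
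\bibitem{sy} M. Shiota and M. Yokoi, Triangulations of subanalytic sets and locally subanalytic manifolds, Trans. Amer. Math. Soc. 286 (1984), 727--750.
\end{thebibliography}

\end{document}
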